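\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}
\newcounter{saved}
\newcommand{\cst}{\mathrm{C}^*}
\newcommand{\cstu}{\mathrm{C}^*_u}
\newcommand{\bst}{\mathrm{B}^*}
\newcommand{\lf}{\mathrm{lf}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\Ad}{Ad}

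\begin{document}

\title[On the vanishing of the K-theory of Roe algebras]{On the vanishing of the K-theory of Roe algebras over groups with finite classifying spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Roe algebra of a finitely generated group determines the group up to quasi-isometry, and the coarse Novikov conjecture predicts that its K-theory retains the coarse K-homology of the group. The conjecture was recently disproved for a disjoint union of finite graphs. We show that it also fails for groups, and that it can fail completely. There is a group with a finite $2$-dimensional classifying space whose Roe algebra has trivial K-theory, although its coarse K-homology contains $\Z^\N$. Every group with a finite aspherical presentation embeds into such a group.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

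Roe algebras translate large-scale geometry into operator algebra. To a uniformly locally finite metric space $X$ one attaches the \emph{uniform Roe algebra} $\cstu(X)$ and the \emph{Roe algebra} $\cst(X)$, both generated by operators which move points a bounded distance (Section~\ref{S.Background} has the definitions for groups). The rigidity problem asks how much of $X$ these algebras remember. Following the work of \v{S}pakula and Willett \cite{SW} and of Braga and Farah \cite{BF}, it now has a complete answer. The algebra $\cst(X)$ determines $X$ up to coarse equivalence \cite{MV}, and $\cstu(X)$ determines $X$ up to bijective coarse equivalence \cite{BBFKVW,Vig}, even for non-metrizable coarse spaces \cite{Zha}.

The motivation given in \cite{BF} for that problem is an older question: how much of $X$ is remembered by the \emph{K-theory} of the algebras? Indices of elliptic operators live in this K-theory, and they define the coarse assembly map
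\[
\mu_X\colon KX_*(X)\to K_*(\cst(X)),
\]
whose domain is the coarse K-homology of $X$ \cite{Roe93,HR95}. Consider the following properties of $X$.
\begin{enumerate}[(I)]
\item\label{I.iso} $\mu_X$ is an isomorphism.
\item\label{I.inj} $\mu_X$ is injective.
\item\label{I.rat} $\mu_X$ is rationally injective.
\item\label{I.non} If $KX_*(X)\otimes\Q\neq0$, then $K_*(\cst(X))\neq0$.
\end{enumerate}
Each property implies the next. The coarse Baum--Connes conjecture is \eqref{I.iso}, and the coarse Novikov conjecture is \eqref{I.inj} or \eqref{I.rat}, depending on the author. The spaces for which these conjectures were designed are finitely generated groups with their word metrics, above all fundamental groups of finite aspherical complexes.

\begin{problem}\label{Problem}
Does every finitely generated group satisfy \eqref{I.rat}, or at least \eqref{I.non}? Is this so for groups with a finite classifying space?
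\end{problem}

The relevant earlier results are the following.
\begin{enumerate}
\item Property \eqref{I.iso} holds for spaces which coarsely embed into a Hilbert space \cite{Yu00}, and \eqref{I.rat} holds for spaces which coarsely embed into a uniformly convex Banach space \cite{KY}. For a group with a finite classifying space, \eqref{I.iso} implies the Novikov conjecture \cite{Roe96}.
\item Ghost projections make \eqref{I.iso} fail for some expanders \cite{HLS}. For expanders of large girth, \eqref{I.iso} fails but \eqref{I.inj} holds \cite{WY}.
\item There are finitely generated groups containing expanders \cite{Gro,Osa}, even with finite classifying spaces \cite{Sap}. They violate the Baum--Connes conjecture with certain coefficients built from the expander \cite{HLS,WY}. These are not the coefficients which describe $\mu_G$.
\item\label{K.OAI} Property \eqref{I.rat} fails for a coarse disjoint union of finite graphs of bounded degree \cite{OAI1}.
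\item For some finitely generated torsion-free group $G$, the assembly map $K_0(BG)\to K_0(\cst_r(G))$ is not rationally injective \cite{OAI2}. A nonzero class in $K_0(BG)$ may vanish in coarse K-homology, so this does not by itself decide Problem~\ref{Problem}.
\setcounter{saved}{\value{enumi}}
\end{enumerate}
To our knowledge, no finitely generated group was known to violate \eqref{I.rat}.

Our results are phrased in terms of \emph{invariant ghost rays} (Definition~\ref{D.Ray}). Such a ray consists of the constant vectors on a tower of expanders inside a group $\Gamma$. The Roe algebra sees it as a ray which stays parallel to all of its translates by a subgroup $H$.
\begin{enumerate}
\setcounter{enumi}{\value{saved}}
\item\label{R.Swindle} If $\Gamma$ contains an $H$-invariant ghost ray, then all K-theory classes carried by cosets of $H$ vanish in the Roe algebra of $\Gamma$ (Theorem~\ref{T.Swindle}).
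\item\label{R.Ray} Invariant ghost rays can be adjoined to groups with $2$-dimensional classifying spaces without raising the dimension (Theorem~\ref{T.Ray}).
\item\label{R.Main} There is a group $G$ with a finite $2$-dimensional classifying space such that
\[
K_0(\cst(G))=K_1(\cst(G))=0,
\]
while $KX_0(G)$ has the product $\Z^\N$ as a direct summand. Moreover, $G$ can be chosen to contain any given group $\Lambda$ with a finite aspherical presentation, and so that $\cstu(\Lambda)\to\cstu(G)$ is zero on K-theory (Theorem~\ref{T.Main}).
\end{enumerate}

By \eqref{R.Main}, every part of Problem~\ref{Problem} has a negative answer.

\begin{cor}
There is a finitely presented torsion-free group, with a finite $2$-dimensional classifying space, which satisfies none of \eqref{I.iso}--\eqref{I.non}. In particular, it is a counterexample to the rational coarse Novikov conjecture.\qed
\end{cor}

Dimension $2$ is the least possible, since groups of dimension $1$ are free. The Roe algebra of $\N$ has trivial K-theory and $KX_*(\N)=0$ (see \cite{Roe96}). So \eqref{R.Main} also shows that the rigidity theorems have no K-theoretic counterpart, even at the level of homology.

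\begin{cor}
There is a group $G$ with a finite classifying space for which word length $G\to\N$ induces an isomorphism on the K-theory of Roe algebras, but not on rational coarse K-homology.\qed
\end{cor}

The closest earlier work is \eqref{K.OAI}. There, averaging over congruence quotients of $\mathrm{SL}_3(\Z)$ placed above a disc kills the index of the boundary circle. We take from \cite{OAI1} the idea of filling a cycle with constant vectors on growing expanders; it has an antecedent in \cite{HLS}. Three further ingredients are needed here. First, we join expanders of large girth by matchings which create no short cycles. This allows us to place the filling inside a group by graphical small cancellation \cite{Gro,Osa}. Second, we let the fillings of different cosets overlap with infinite multiplicity. Ghostness keeps the resulting operators locally compact, and this is why all of K-theory vanishes rather than one class. Third, we prove a version of Sapir's embedding theorem \cite{Sap} in which one finite complex serves all input groups. The construction can then be applied to its own output.

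Section~\ref{S.Background} fixes notation and states the results which we quote. We prove \eqref{R.Swindle} in Section~\ref{S.Swindle}. The tower of expanders is built in Section~\ref{S.Tower} and used in Section~\ref{S.Ray} to prove \eqref{R.Ray}. Section~\ref{S.Higman} contains the embedding theorem, and Section~\ref{S.Main} the proof of \eqref{R.Main}.

\section{Background}\label{S.Background}

\subsection{Roe algebras of groups}
Let $G$ be a countable group, $\cH$ a separable infinite-dimensional Hilbert space, and $\cK$ the algebra of compact operators on $\cH$. We write $e_{xy}$ for matrix units, $\lambda_g$ for left translation on $\ell_2(G)$, and $g\xi$ for $\lambda_g\xi$. The operator $\zeta\mapsto\langle\zeta,\eta\rangle\xi$ is denoted $\xi\odot\eta$.

An operator $T=(T_{xy})$ on $\ell_2(G)$ or $\ell_2(G)\otimes\cH$ is \emph{supported by} $F\subset G$ if $T_{xy}=0$ whenever $x^{-1}y\notin F$. Conjugation by $\lambda_g$ preserves this property.

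\begin{defi}
Let $H$ be a subgroup of $G$. We denote by $\bst(G,H)$ the norm closure of the bounded operators on $\ell_2(G)\otimes\cH$ which are supported by finite subsets of $H$. We denote by $\cst(G,H)$ the closure of those among them whose entries are compact. The \emph{Roe algebra} of $G$ is $\cst(G)=\cst(G,G)$. The \emph{uniform Roe algebra} $\cstu(G)$ is the closure of the bounded operators on $\ell_2(G)$ which are supported by finite sets.
\end{defi}

The algebra $\cst(G,H)$ is an ideal of $\bst(G,H)$. It is the closed span of the operators
\begin{equation}\label{E.Gen}
\sum_{x\in G}e_{x,xh}\otimes f(x),\qquad h\in H,\quad f\in\ell_\infty(G,\cK),
\end{equation}
and it is isomorphic to $\ell_\infty(G,\cK)\rtimes_rH$, where $H$ acts by right translation. The inclusion $\ell_2(H)\subset\ell_2(G)$ makes $\cstu(H)$ a corner of $\cstu(G)$.

The next notion is the approximability of \cite{BF}, with one entourage serving a whole family.

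\begin{defi}
A bounded family $(T_k)$ of operators on $\ell_2(G)$ is \emph{equi-approximable} if for every $\eps>0$ there is a finite $F\subset G$ such that each $T_k$ is within $\eps$ of an operator supported by $F$.
\end{defi}

Equi-approximability is preserved by adjoints, termwise products, multiplication by bounded sequences of scalars, and conjugation by left translations.

The following lemma is known (see \cite{MV2}). We include its short proof.

\begin{lemma}\label{L.Compact}
If $T\in\bst(G,H)$ and $(e_{yy}\otimes1)T$ is compact for all $y\in G$, then $T\in\cst(G,H)$.
\end{lemma}

\begin{proof}
Fix $\eps>0$, and choose $\eps_y>0$ with $\sum_y\eps_y<\eps$. Choose finite rank projections $p_y$ on $\cH$ with $\|(e_{yy}\otimes(1-p_y))T\|<\eps_y$. Then $p=\sum_ye_{yy}\otimes p_y$ belongs to $\cst(G,H)$, and hence so does $pT$. Finally, $\|T-pT\|<\eps$.
\end{proof}

We use two standard facts about a $*$-homomorphism $\varphi$ into an ideal of a unital $\cst$-algebra $B$ \cite[Section~4.6]{HR00}. If $w\in B$ is a partial isometry and $w^*w$ acts as the identity on the range of $\varphi$, then $(\Ad w\circ\varphi)_*=\varphi_*$ on K-theory. If $\varphi$ is the sum of two $*$-homomorphisms with orthogonal ranges, then $\varphi_*$ is the sum of the induced maps.

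\subsection{Coarse K-homology}
For a finitely generated group $G$, the group $KX_*(G)$ is the direct limit of the locally finite K-homology groups $K^\lf_*$ of its Rips complexes. If $G$ has a finite classifying space with universal cover $EG$, then $KX_*(G)\cong K_*^\lf(EG)$ \cite{HR95}. Recall that classes in $K_*^\lf$ can be pushed forward along proper maps and restricted to open subsets, and that $K_*^\lf$ takes countable disjoint unions to products. Also, $K_0^\lf(\R^2)\cong\Z$, and restriction to an open disc is an isomorphism.

\subsection{Labelled graphs and aspherical complexes}
Given a finite alphabet $S$, let $R_S$ be the \emph{rose}, with one vertex and one oriented loop for each letter. An \emph{$S$-labelled graph} is a graph with oriented edges, each carrying a letter of $S$; equivalently, it is a graph with a combinatorial map to $R_S$. It is \emph{folded} if this map is locally injective. A path is \emph{reduced} if it does not backtrack. Its \emph{label} is a word in $S^{\pm1}$, which is said to be \emph{read from} its initial vertex. In a folded graph a path is determined by its label and any one of its vertices, with its position along the path.

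A connected CW complex is \emph{aspherical} if its universal cover is contractible, and a presentation is aspherical if its presentation complex is. The fundamental group of a finite-dimensional aspherical complex is torsion-free.

\begin{theorem}[Whitehead; see {\cite[Theorem 1B.11]{Hat}}]\label{T.Whitehead}
A graph of aspherical CW complexes whose edge maps are injective on fundamental groups is aspherical. Its fundamental group is that of the associated graph of groups, and the vertex groups embed into it.
\end{theorem}

\begin{theorem}[Sapir {\cite[Theorem 1.1]{Sap}}]\label{T.Sapir}
A finitely generated group with a recursive aspherical presentation embeds into a group with a finite aspherical presentation.
\end{theorem}

\section{Ghost rays and an Eilenberg swindle}\label{S.Swindle}

In this section we prove \eqref{R.Swindle}.

\begin{defi}\label{D.Ray}
Let $H$ be a subgroup of a countable group $\Gamma$. An \emph{$H$-invariant ghost ray in $\Gamma$} is a sequence $(\xi_k)_{k\geq0}$ of finitely supported unit vectors in $\ell_2(\Gamma)$ such that
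\begin{enumerate}[(i)]
\item $\|\xi_k\|_\infty\to0$,
\item the vectors $h\xi_k$, for $h\in H$ and $k\geq0$, have pairwise disjoint supports,
\item the family $(\xi_{k+1}\odot\xi_k)_k$ is equi-approximable, and
\item for every $h\in H$, the family $(h\xi_k\odot\xi_k)_k$ is equi-approximable.
\end{enumerate}
\end{defi}

The name reflects the fact that $\sum_k\xi_k\odot\xi_k$ is a non-compact ghost projection in $\cstu(\Gamma)$. An $H$-invariant ghost ray in $\Gamma$ remains one in every countable group containing $\Gamma$.

\begin{theorem}\label{T.Swindle}
Let $H\leq\Gamma\leq G$ be countable groups, and suppose that $\Gamma$ contains an $H$-invariant ghost ray. Then the inclusions
\[
\cst(G,H)\to\cst(G,\Gamma)\qquad\text{and}\qquad\cstu(H)\to\cstu(\Gamma)
\]
induce the zero map on K-theory.
\end{theorem}

\begin{proof}
Let $(\xi_k)$ be the ray, and put $\cH'=\ell_2(\N)\otimes\ell_2(G)\otimes\cH$. Define isometries $V_k\colon\ell_2(G)\otimes\cH\to\ell_2(G)\otimes\cH'$ by
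\[
V_k(\delta_x\otimes\eta)=x\xi_k\otimes\delta_k\otimes\delta_x\otimes\eta.
\]
Their ranges are orthogonal. We fix a unitary $\cH'\cong\cH$ and so regard the $V_k$ as operators on $\ell_2(G)\otimes\cH$. For $T\in\cst(G,H)$ let
\[
\varphi_0(T)=V_0TV_0^*,\qquad\varphi(T)=\sum_{k\geq0}V_kTV_k^*,\qquad W=\sum_{k\geq0}V_{k+1}V_k^*,
\]
where the sums converge strongly. Since $\xi_0$ is finitely supported, $V_0$ is an isometry in $\bst(G,\Gamma)$. So $\varphi_0$ maps into $\cst(G,\Gamma)$ and induces the same map on K-theory as the inclusion.

\begin{claim}
The range of $\varphi$ is contained in $\cst(G,\Gamma)$, and $W\in\bst(G,\Gamma)$.
\end{claim}

\begin{proof}
As $\varphi$ is a $*$-homomorphism, it suffices to consider $T$ of the form \eqref{E.Gen}. Then
\begin{equation}\label{E.Phi}
\varphi(T)=\sum_{k,x}\lambda_x(\xi_k\odot h\xi_k)\lambda_x^*\otimes e_{kk}\otimes e_{x,xh}\otimes f(x).
\end{equation}
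Whatever operators are placed in the first tensor factor, the summands have orthogonal ranges and orthogonal initial spaces, because of the second and third factors. Given $\eps>0$, use (iv) to replace each $\xi_k\odot h\xi_k$ by an operator within $\eps$ of it and supported by a fixed finite set $F\subset\Gamma$. The new sum is supported by $F$ and is within $\eps\|f\|$ of $\varphi(T)$. Hence $\varphi(T)\in\bst(G,\Gamma)$. The same argument, using (iii), applies to
\[
W=\sum_{k,x}\lambda_x(\xi_{k+1}\odot\xi_k)\lambda_x^*\otimes e_{k+1,k}\otimes e_{xx}\otimes1.
\]

Fix $y\in G$ and multiply \eqref{E.Phi} on the left by $e_{yy}\otimes1$. The summand indexed by $(k,x)$ is compact and has norm at most $|\xi_k(x^{-1}y)|\,\|f\|$. Each $\xi_k$ is finitely supported, so by (i) only finitely many of these norms exceed a given positive number. The summands are orthogonal, and therefore $(e_{yy}\otimes1)\varphi(T)$ is compact. Lemma~\ref{L.Compact} now gives $\varphi(T)\in\cst(G,\Gamma)$.
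\end{proof}

The operator $W$ is a partial isometry and $W^*W=\sum_kV_kV_k^*$. Moreover, $\varphi$ is the sum of $\varphi_0$ and $\Ad W\circ\varphi$, which have orthogonal ranges. Thus $\varphi_*=(\varphi_0)_*+\varphi_*$, and $(\varphi_0)_*=0$.

For the uniform Roe algebras, define $U_k\colon\ell_2(H)\to\ell_2(\Gamma)$ by $U_k\delta_x=x\xi_k$. By (ii), these are isometries with orthogonal ranges. If $T=\sum_{x\in H}f(x)e_{x,xh}$ with $f\in\ell_\infty(H)$ and $h\in H$, then
\[
\sum_kU_kTU_k^*=\sum_k\sum_{x\in H}f(x)\,\lambda_x(\xi_k\odot h\xi_k)\lambda_x^*.
\]
An approximant to $\xi_k\odot h\xi_k$ can be cut down to the supports of $\xi_k$ and $h\xi_k$ without increasing the error. By (ii) the summands are then orthogonal, so this operator belongs to $\cstu(\Gamma)$. Similarly $\sum_kU_{k+1}U_k^*\in\cstu(\Gamma)$, and as above we get $(\Ad U_0)_*=0$. Let $J\colon\ell_2(H)\to\ell_2(\Gamma)$ be the inclusion. Then $U_0J^*$ is a partial isometry in $\cstu(\Gamma)$, and so $(\Ad J)_*=(\Ad U_0)_*=0$.
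\end{proof}

\section{A tower of expanders with small cancellation}\label{S.Tower}

Here we construct one labelled graph, which is used in the rest of the paper. A \emph{piece} in a folded graph is a reduced path whose label can also be read from a vertex other than its initial vertex. Reverses and subpaths of pieces are pieces.

\begin{prop}\label{P.Tower}
There are a finite alphabet $S$, a connected folded $S$-labelled graph $\Theta$ in which every letter occurs, and a function $\ell$ from the vertices of $\Theta$ to the positive integers, with the following properties.
\begin{enumerate}[(a)]
\item The graph $\Theta$ is obtained from a disjoint union of finite connected $4$-regular graphs $X_k$, $k\geq64$, as follows. For each $k$ and each $i\in\{0,1,2,3\}$ there is an injection $\sigma_{k,i}\colon X_k\to X_{k+1}$ of vertex sets, and an edge is added from each $q\in X_k$ to $\sigma_{k,i}(q)$.
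\item We have $4\leq|X_{k+1}|/|X_k|\leq2^{10}$. There is $c>0$ such that the Laplacian of every $X_k$ has spectrum in $\{0\}\cup[c,8]$.
\item The vertices within distance $10\ell(q)$ of a vertex $q$ span a tree, and $\ell\leq2\ell(q)$ on this tree.
\item Every piece starting at $q$ has length less than $\ell(q)$.
\item The graphs $X_k$, the maps $\sigma_{k,i}$ and the labels can be computed from $k$.
\end{enumerate}
\end{prop}

We first construct the graph and then its labelling. The vertices of $X_k$ are said to have \emph{level} $k$.

\begin{lemma}\label{L.Graph}
There is a computable graph $\Theta$ satisfying (a) and (b), with $|X_k|\leq2^{6k+3}$, in which every cycle through a vertex of level $k$ has length greater than $k$.
\end{lemma}

\begin{proof}
Let $p_k$ be the least prime greater than $4^k$, so that $p_k<2\cdot4^k$. Following \cite{Mar}, let $X_k$ be the Cayley graph of $\mathrm{SL}_2(\Z/p_k\Z)$ with respect to
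$\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$.
Then $2^{6k-1}\leq|X_k|\leq2^{6k+3}$, which gives the first part of (b). The uniform spectral gap follows from Selberg's theorem, or from \cite[Theorem~1]{BG}. The two matrices freely generate a subgroup of $\mathrm{SL}_2(\Z)$, and a word of length $n$ in them has entries bounded by $3^n$. Since $3^k+1<p_k$, the girth of $X_k$ exceeds $k$.

We add the remaining edges one at a time, in increasing order of $k$. All degrees will be at most $12$. Let $\sigma_{k,i}(q)$ be the first vertex of $X_{k+1}$ which is not yet a value of $\sigma_{k,i}$, and whose distance from $q$ in the graph built so far exceeds $k$. Such a vertex exists, because at most $|X_k|+12^{k+1}\leq2|X_k|$ vertices are excluded.

Consider a cycle which is not contained in a single level, and suppose that its last added edge joins $X_m$ to $X_{m+1}$. Then its length exceeds $m+1$, and all of its vertices have level at most $m+1$. This proves the last assertion.
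\end{proof}

For a vertex $q$ of level $k$, let $j(q)\geq6$ be the integer $j$ with $2^j\leq k<2^{j+1}$. Put
\[
L_j=2^{j-5}\qquad\text{and}\qquad\ell(q)=L_{j(q)}.
\]
Let $\Theta_j$ be the finite subgraph spanned by the vertices whose levels lie in $[2^j-L_j,2^{j+1}+L_j]$. A path of length at most $\ell(q)$ starting at $q$ stays in $\Theta_{j(q)}$. The graphs $\Theta_j$ with $j$ of a given parity are pairwise disjoint. By Lemma~\ref{L.Graph}, $\Theta_j$ has girth greater than $L_j$ and at most $C_0^{L_j}$ vertices, for an absolute constant $C_0$.

The next lemma is essentially Osajda's labelling theorem \cite{Osa}. We recall the argument because we need the labels to be computable.

\begin{lemma}\label{L.Labels}
There are $m\in\N$ and a computable sequence of labellings $f_j$ of the graphs $\Theta_j$ by $\{1,\dots,m\}$ such that
\begin{enumerate}[(i)]
\item each $\Theta_j$ is folded,
\item distinct reduced paths of length $L_j$ in $\Theta_j$ have distinct labels, and
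\item if $i<j$, no reduced path of length $L_i$ in $\Theta_j$ has the same label as a reduced path in $\Theta_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
We show that, for a suitable $m$, every choice of $f_i$ for $i<j$ admits an $f_j$. It can then be found by exhaustive search. Label the edges of $\Theta_j$ independently and uniformly at random. Consider three kinds of bad events, each with a \emph{size}.
\begin{itemize}
\item Size $1$: two given adjacent edges get the same letter.
\item Size $L_i$, for $i<j$: a given reduced path of length $L_i$ gets the label of some reduced path in $\Theta_i$.
\item Size $L_j$: two given reduced paths of length $L_j$, which never traverse the same edge at the same step, get the same label.
\end{itemize}
If no bad event occurs, then (i)--(iii) hold. Indeed, in a folded graph, two paths with the same label which traverse the same edge at the same step are equal.

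The paths above repeat no edge, by the bound on the girth. So an event of the second kind has probability at most $(12C_0/m)^{L_i}$. An event of the third kind imposes $L_j$ equations, each between the letters of two different edges, and each edge appears in at most two equations. At least $L_j/2$ of the equations are independent, so the probability is at most $m^{-L_j/2}$. Hence there is an absolute constant $C\geq1$ such that an event of size $L$ involves at most $2L$ edges and has probability at most $C^Lm^{-L/2}$, and such that each edge is involved in at most $C^L$ events of size $L$.

Give an event $E$ of size $L$ the weight $x(E)=(4C)^{-L}$. The product of $1-x(E')$ over the events $E'$ involving a fixed edge is at least $1-\sum_{L\geq1}4^{-L}=2/3$. If $m\geq81C^4$, then
\[
C^Lm^{-L/2}\leq(4C)^{-L}(2/3)^{2L}.
\]
So the probability of each $E$ is at most $x(E)\prod(1-x(E'))$, the product being over the events which share an edge with $E$. By the Lov\'asz local lemma \cite[Lemma~5.1.1]{AS}, some labelling avoids all bad events.
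\end{proof}

\begin{proof}[Proof of Proposition~\ref{P.Tower}]
Let $q$ have level $k$, and put $r=10\ell(q)$. Then $3r+1\leq k$. If the ball of radius $r$ about $q$ did not span a tree, it would contain a cycle of length at most $2r+1\leq k-r$. Its vertices have level at least $k-r$, which contradicts Lemma~\ref{L.Graph}. Levels in this ball are less than $2^{j(q)+2}$, so (c) holds.

Label an edge $e$ from $q$ to $q'$ by the quadruple
\[
\big(j(q)\bmod2,\ \ j(q')\bmod2,\ \ f_{\mathrm{even}}(e),\ \ f_{\mathrm{odd}}(e)\big).
\]
Here $f_{\mathrm{even}}(e)=f_j(e)$ if $e$ lies in $\Theta_j$ for an even $j$, and $f_{\mathrm{even}}(e)=0$ if there is no such $j$; we define $f_{\mathrm{odd}}$ in the same way. Let $S$ be the set of quadruples which occur. All edges at $q$ lie in $\Theta_{j(q)}$, so $\Theta$ is folded. Property (e) is clear.

Suppose that a reduced word of length $\ell(q)$ can be read from $q$ and from $q'\neq q$. Its first letter shows that $j(q)$ and $j(q')$ have the same parity. Let $i$ be the smaller of the two, and consider the prefix of length $L_i$. The two paths which it labels lie in $\Theta_{j(q)}$ and $\Theta_{j(q')}$, and they have the same label with respect to $f_{j(q)}$ and $f_{j(q')}$. This contradicts Lemma~\ref{L.Labels}(ii) if $j(q)=j(q')$, and Lemma~\ref{L.Labels}(iii) otherwise. So (d) holds.
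\end{proof}

\section{Groups with invariant ghost rays}\label{S.Ray}

This section is devoted to \eqref{R.Ray}. Let $R$ be the rose on three letters $y_1,y_2,y_3$ not in $S$.

\begin{defi}
A \emph{marked complex} is a countable aspherical CW complex $Y$ of dimension at most $2$, together with a copy of $R$ as a subcomplex, such that $y_1,y_2,y_3$ are nontrivial in $\pi_1(Y)$ and generate it.
\end{defi}

Let $\beta\colon\Theta\to R_S$ be the labelling. Let $\alpha\colon\Theta\to R$ send the edges given by $\sigma_{k,i}$ to the loop $y_i$, for $i=1,2,3$, and collapse all other edges. The collapsed edges form a connected spanning subgraph of $\Theta$, so $\alpha$ is surjective on fundamental groups. For a marked complex $Y$, form the double mapping cylinder
\[
Z(Y)=R_S\cup_\beta(\Theta\times[0,1])\cup_\alpha Y.
\]
Fix a vertex $o$ of $\Theta$. We use $\{o\}\times[0,1]$ to identify the base points of $R_S$ and $Y$.

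\begin{theorem}\label{T.Ray}
Let $Y$ be a marked complex, $H=\pi_1(Y)$ and $\Gamma=\pi_1(Z(Y))$. Then $Z(Y)$ is aspherical, $H\to\Gamma$ is injective, and every letter of $S$ is nontrivial in $\Gamma$. Moreover, $\Gamma$ contains an $H$-invariant ghost ray.
\end{theorem}

The first sentence of the conclusion is a small cancellation statement, of the kind found in \cite{Ols,Gru,Osa}. Since $\Theta$ is infinite and the bound $\ell$ on its pieces varies, we prove it directly, by building the universal cover of $Z(Y)$ in layers.

Let $\widetilde Y$ be the universal cover of $Y$, and let $\widetilde\Theta\to\Theta$ be its pullback along $\alpha$. This is a connected folded labelled graph. Its vertices are the pairs $(h,q)$ with $h\in H$ and $q\in\Theta$. An edge $e$ from $q$ to $q'$ lifts to edges from $(h,q)$ to $(h\alpha(e),q')$.

Let $\Omega$ be a connected folded $S$-labelled graph. The \emph{fibre product} $\Omega\times_S\Theta$ has the pairs $(v,q)$ as vertices. It has an edge labelled $s$ from $(v,q)$ to $(v',q')$ whenever there are such edges from $v$ to $v'$ and from $q$ to $q'$. Both of its projections are locally injective. We call its connected components the \emph{sheets} of $\Omega$.

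\begin{defi}
A sheet is \emph{full} if its projection to $\Theta$ is a covering isomorphic to $\widetilde\Theta\to\Theta$. It is \emph{small} if each reduced path in it projects to a concatenation of at most two pieces of $\Theta$. The graph $\Omega$ is \emph{admissible} if each of its sheets is full or small.
\end{defi}

By Proposition~\ref{P.Tower}(c) and (d), a reduced path starting at a vertex $(v,q)$ of a small sheet has length less than $\ell(q)+2\ell(q)$. So a small sheet is a finite tree, and it projects injectively into the ball of radius $3\ell(q)$ about $q$.

The graph $\widetilde\Theta$ is admissible. Indeed, the graph of the map $\widetilde\Theta\to\Theta$ is a full sheet, and reduced paths in all other sheets project to pieces.

\begin{lemma}\label{L.Layer}
Every admissible graph $\Omega$ is a subgraph of an admissible graph $\Omega'$ with the following properties.
\begin{enumerate}[(i)]
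\item $\Omega'$ is obtained by attaching trees to $\Omega$ and then gluing on, for each small sheet $P$ of $\Omega$, a copy $C_P$ of $\widetilde\Theta$ along a subtree of $C_P$.
\item Each $C_P$ maps isomorphically onto a sheet of $\Omega'$, whose part over $\Omega$ is $P$.
\item The full sheets of $\Omega'$ are those of $\Omega$ and those in (ii).
\end{enumerate}
\end{lemma}

\begin{proof}
Attach trees to $\Omega$ so as to obtain a covering $\widehat\Omega$ of $R_S$. For each small sheet $P$, take a copy $C_P$ of $\widetilde\Theta$ and identify $P$ with a subtree of $C_P$, by lifting its projection to $\Theta$. Fix a vertex $c_P$ of $P$, and let $\ell_P$ be the value of $\ell$ at its projection. Let $N_P\subset C_P$ be spanned by the vertices within distance $10\ell_P$ of $c_P$. By Proposition~\ref{P.Tower}(c), $N_P$ is a tree which contains $P$ and projects injectively to $\Theta$. Every piece starting in its projection has length less than $2\ell_P$.

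The projection $P\to\Omega$ extends uniquely to a label-preserving map $\jmath_P\colon N_P\to\widehat\Omega$. Let $\Omega^+$ be the union of $\Omega$ and the images of all the maps $\jmath_P$. Let $\Omega'$ be obtained by gluing each $C_P$ to $\Omega^+$ along $\jmath_P$. Then (i) holds.

Let $z$ be a vertex of $N_P\setminus P$. The geodesic in $N_P$ from $P$ to $z$ starts at some $(v,q)\in P$ and has some label $w$. The first letter of $w$ cannot be read from $v$ in $\Omega$, since otherwise the first edge would belong to $P$. So $\jmath_P$ maps this geodesic onto the geodesic from $\Omega$ to $\jmath_P(z)$, in one of the attached trees. In particular, $\jmath_P(z)$ lies outside $\Omega$ and determines $v$ and $w$.

Call a vertex of $C_P$ \emph{remote} if its distance from $c_P$ is at least $5\ell_P$.

\begin{claim}\label{C.Remote}
A remote vertex of $C_P$ is identified in $\Omega'$ with no other vertex of any $C_{P'}$, and with no vertex of $\Omega$.
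\end{claim}

\begin{proof}
Vertices outside $N_P$ are not glued to anything, and vertices of $P$ are not remote. So let $z\in N_P\setminus P$, with $v$, $q$ and $w$ as above, and suppose that $\jmath_P(z)=\jmath_{P'}(z')$ for some $(P',z')\neq(P,z)$. The geodesic from $P'$ to $z'$ has label $w$ and starts at a vertex $(v,q')$. If $q'=q$, then $P'=P$ and $z'=z$. So $q'\neq q$, and $w$ labels a piece starting at $q$. Hence $|w|<2\ell_P$, and $z$ is at distance less than $3\ell_P+2\ell_P$ from $c_P$.
\end{proof}

By Claim~\ref{C.Remote}, the edges of $\Omega'$ at a remote vertex of $C_P$ are exactly those of $C_P$. An edge of $\Omega'$ which is not in $\Omega^+$ lies in some $C_P$, and both of its endpoints are at distance at least $10\ell_P$ from $c_P$. So at all non-remote vertices the edges belong to $\Omega^+\subset\widehat\Omega$. It follows that $\Omega'$ is folded.

The maps $C_P\to\Omega'$ and $C_P\to\Theta$ define a map $C_P\to\Omega'\times_S\Theta$. It is injective, by Claim~\ref{C.Remote} and because $N_P$ injects into $\Theta$. Its image is a whole component, because $C_P\to\Theta$ is a covering. This proves (ii). For the same reason, full sheets of $\Omega$ remain sheets of $\Omega'$. We have now accounted for all sheets of $\Omega'$ which have a vertex over $\Omega$. It remains to prove the following.

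\begin{claim}
A sheet of $\Omega'$ with no vertex over $\Omega$ is small.
\end{claim}

\begin{proof}
Take a reduced path in this sheet, and let $\gamma$ and $\bar\gamma$ be its projections to $\Omega'$ and to $\Theta$. Suppose that a subpath of $\gamma$ is the image of a path $\tau$ in some $C_P$. The projection of $\tau$ to $\Theta$ and the corresponding subpath of $\bar\gamma$ have the same label. They start at different vertices, since otherwise our sheet would meet the one in (ii). So both are pieces. It therefore suffices to split $\gamma$ into at most two subpaths, each of which is the image of a path in some $C_P$.

Suppose first that $\gamma$ contains an edge outside $\Omega^+$. Then it passes through a vertex of some $C_P$ at distance at least $10\ell_P$ from $c_P$. Follow $\gamma$ from this vertex in either direction. It follows a path of $C_P$ for as long as the vertices are remote. If it reached a non-remote vertex, we would obtain a piece of length greater than $5\ell_P$ starting in the projection of $N_P$, which is impossible. So all of $\gamma$ is the image of a path in $C_P$.

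Otherwise $\gamma$ lies in $\Omega^+$ and avoids $\Omega$, so it lies in one of the attached trees. It first moves towards $\Omega$ and then away from it. Each of the two parts lies on the geodesic from $\Omega$ to a vertex $\jmath_P(z)$, and so is the image of a path in $N_P$.
\end{proof}

This proves (iii) and the admissibility of $\Omega'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.Ray}]
Let $\Omega_0=\widetilde\Theta$, $\Omega_{n+1}=\Omega_n'$ and $\Omega_\infty=\bigcup_n\Omega_n$. Every sheet of $\Omega_\infty$ is full. Since every letter occurs in $\Theta$, every letter and its inverse can be read from every vertex of $\Omega_\infty$. So $\Omega_\infty\to R_S$ is a covering. Its pullback along $\beta$ is $\Omega_\infty\times_S\Theta$, a disjoint union of copies of $\widetilde\Theta$.

Let $M$ be the mapping cylinder of the lift $\widetilde\Theta\to\widetilde Y$ of $\alpha$. It is contractible. Attach one copy of $M$ to $\Omega_\infty$ for each sheet, along the projection of that sheet to $\Omega_\infty$. The result is a covering space $\widetilde Z$ of $Z(Y)$.

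Let $\widetilde Z_n\subset\widetilde Z$ consist of $\Omega_n$ and the copies of $M$ attached along full sheets of $\Omega_n$. Then $\widetilde Z_0=M$. By Lemma~\ref{L.Layer}, $\widetilde Z_{n+1}$ is obtained from $\widetilde Z_n$ by attaching trees and then gluing on copies of $M$ along subtrees of $M$. Each copy deformation retracts onto its subtree. So every $\widetilde Z_n$ is contractible, and hence so is $\widetilde Z$.

Thus $Z(Y)$ is aspherical. The components of the preimage of $Y$ in $\widetilde Z$ are simply connected, so $H\to\Gamma$ is injective. The graph $\Omega_\infty$ is the Cayley graph of $\Gamma$ with respect to $S$, and we obtain a label-preserving embedding $\iota$ of $\widetilde\Theta=\Omega_0$ into it, with $\iota(1,o)=1$. Each letter of $S$ labels an edge of $\widetilde\Theta$ with distinct endpoints, so it is nontrivial in $\Gamma$. For a loop $\gamma$ at $o$ we have $\beta(\gamma)=\alpha(\gamma)$ in $\Gamma$. Consequently,
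\[
\iota(h,q)=h\,\iota(1,q)\qquad\text{for all $h\in H$ and $q\in\Theta$.}
\]

For $k\geq64$, let $\xi_k$ be the normalized characteristic function of $\iota(\{1\}\times X_k)$. We check that this sequence, reindexed to start at $0$, satisfies Definition~\ref{D.Ray}. Condition (i) holds because $|X_k|\to\infty$, and (ii) holds because $\iota$ is injective.

Let $\chi_k$ be the projection onto $\ell_2(\iota(\{1\}\times X_k))$, and let $\Delta_k$ be the Laplacian of this copy of $X_k$, extended by zero. Both are supported by $S^{\pm1}\cup\{1\}$. For $n\geq1$,
\[
\|(\chi_k-\Delta_k/8)^n-\xi_k\odot\xi_k\|\leq(1-c/8)^n.
\]
So the projections $P_k=\xi_k\odot\xi_k$ are equi-approximable.

Put $y_0=1$. For $i\in\{0,1,2,3\}$, let $A_{k,i}$ be the partial isometry which sends $\delta_{\iota(1,q)}$ to $\delta_{\iota(y_i,\sigma_{k,i}(q))}$ for $q\in X_k$, and kills the other basis vectors. It is supported by $S^{\pm1}$, and
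\[
t_k:=\langle A_{k,i}\xi_k,y_i\xi_{k+1}\rangle=\big(|X_k|/|X_{k+1}|\big)^{1/2}\geq2^{-5}.
\]
Therefore the operators
\[
y_i\xi_{k+1}\odot\xi_k=t_k^{-1}\,(\lambda_{y_i}P_{k+1}\lambda_{y_i}^*)\,A_{k,i}\,P_k
\]
are equi-approximable. For $i=0$ this is (iii). The identity
\[
y_i\xi_k\odot\xi_k=\lambda_{y_i}(\xi_{k+1}\odot\xi_k)^*\lambda_{y_i}^*\,(y_i\xi_{k+1}\odot\xi_k)
\]
then gives (iv) for $h=y_1,y_2,y_3$. Finally, the elements $h$ for which (iv) holds form a subgroup, because
\[
gh\xi\odot\xi=\lambda_g(h\xi\odot\xi)\lambda_g^*\,(g\xi\odot\xi)
\quad\text{and}\quad
h^{-1}\xi\odot\xi=\lambda_h^*(h\xi\odot\xi)^*\lambda_h
\]
for every unit vector $\xi$.
\end{proof}

The relations which define $\Gamma$ over $H$ do not depend on $Y$. We record this for later use.

\begin{cor}\label{C.Words}
Let $\cA=\{y_1,y_2,y_3\}\cup S$. There is a computable sequence $(r_i)_{i\geq1}$ of reduced words over $\cA$, each involving at least two letters, with the following property. For every marked complex $Y$, the complex obtained from $Y\vee R_S$ by attaching a $2$-cell along each $r_i$ is aspherical. Its fundamental group $\Gamma$ contains $\pi_1(Y)$ and a $\pi_1(Y)$-invariant ghost ray, and every letter of $\cA$ has infinite order in $\Gamma$.
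\end{cor}

\begin{proof}
A computable spanning tree of $\Theta$ gives a computable free basis $(\gamma_i)$ of $\pi_1(\Theta,o)$. Let $r_i$ be the reduced form of $\alpha(\gamma_i)\beta(\gamma_i)^{-1}$. It is nonempty because $\Theta$ is folded. Replacing $\Theta$ by a wedge of circles and collapsing $\{o\}\times[0,1]$ shows that the complex in the statement is homotopy equivalent to $Z(Y)$. So Theorem~\ref{T.Ray} applies. The letters are nontrivial in the torsion-free group $\Gamma$, and hence have infinite order. Taking $Y=R$, we see that no $r_i$ is a power of a single letter.
\end{proof}

\section{A uniform aspherical embedding theorem}\label{S.Higman}

We now replace the infinitely many cells of Corollary~\ref{C.Words} by a finite complex. Applying Theorem~\ref{T.Sapir} to $\Gamma$ would give a complex which depends on $Y$, and this is not enough for Section~\ref{S.Main}. Instead we apply it to auxiliary groups which depend only on the words $r_i$. The argument is in the spirit of Higman's rope trick \cite{Hig}.

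\begin{theorem}\label{T.Higman}
Let $\cA$ be a finite alphabet, and let $(r_i)_{i\geq1}$ be a computable sequence of reduced words over $\cA$, each involving at least two letters. There is a finite connected $2$-complex $Q_0\supset R_\cA$ with the following property.

Let $Y'\supset R_\cA$ be a connected CW complex, and let $B$ be obtained from $Y'$ by attaching a $2$-cell along each $r_i$. Suppose that $B$ is aspherical and that every letter has infinite order in $\Gamma=\pi_1(B)$. Then $Y'\cup_{R_\cA}Q_0$ is aspherical, and the inclusion of $Y'$ induces an embedding of $\Gamma$ into its fundamental group.
\end{theorem}

\begin{proof}
Let $\Xi$ be the disjoint union of labelled cycles, the $i$-th of which spells $r_i$. Number its vertices $p$ and its edges $e$, cycle by cycle, by distinct positive integers $n(p)$ and $n(e)$. Take new letters $a,b$, and $a_s,b_s$ for $s\in\cA$. We write $F(\cdot)$ for free groups. For a vertex $p$, and for an edge $e$ from $p$ to $q$ with label $s$, put
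\[
z_p=a^{-n(p)}ba^{n(p)},\qquad v_e=z_p^{-1}sz_q,\qquad c_e=a_s^{-n(e)}b_sa_s^{n(e)}.
\]
The $z_p$ are freely independent, and so are the $c_e$. If a set of edges forms a forest, then the corresponding elements $z_p^{-1}z_q$ are freely independent in $F(a,b)$. Killing the letters of $\cA$ sends $v_e$ to $z_p^{-1}z_q$, so the corresponding $v_e$ are freely independent too. By the hypothesis on the words, the edges with a given label form a forest.

\medskip\noindent\emph{The auxiliary groups.}
For $s\in\cA$ let
\[
L_s=\langle s,a,b,a_s,b_s\mid v_e=c_e\text{ for all $e$ labelled $s$}\rangle.
\]
This is an amalgam of $F(s,a,b)$ and $F(a_s,b_s)$ over a free group. The presentation is aspherical by Theorem~\ref{T.Whitehead}.

Let $A=\langle t_e,\ e\in\Xi\mid\partial_1,\partial_2,\dots\rangle$, where $\partial_i$ is the product of the $t_e^{\pm1}$ around the $i$-th cycle. The presentation complex collapses to a rose, and $A$ is freely generated by the $t_e$ with one edge of each cycle omitted. So the $t_e$ with $e$ labelled $s$ freely generate a subgroup $A_s$. Let $D$ be obtained by amalgamating $A$ with $F(a_s,b_s)$ over $A_s$, by $t_e=c_e$, for each $s$ in turn. By Theorem~\ref{T.Whitehead} the resulting presentation is aspherical. Eliminating the generators $t_e$ does not change its homotopy type, and gives the aspherical presentation
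\[
D=\langle a_s,b_s,\ s\in\cA\mid w_1,w_2,\dots\rangle,
\]
where $w_i$ is the product of the $c_e^{\pm1}$ around the $i$-th cycle.

These presentations are recursive. Indeed, their relators are listed by an algorithm, and after cyclic reduction $v_ec_e^{-1}$ has length at least $n(e)$, while $w_i$ has length at least $i$. By Theorem~\ref{T.Sapir}, there are embeddings $L_s\leq\pi_1(K_s)$ and $D\leq\pi_1(K)$, where $K_s$ and $K$ are finite aspherical $2$-complexes.

\medskip\noindent\emph{The complex $Q_0$.}
Start with the rose on $\cA\cup\{a,b\}$. For each $s$, join the subrose on $\{s,a,b\}$ to $K_s$ by the mapping cylinder of a cellular map inducing $F(s,a,b)\leq L_s\leq\pi_1(K_s)$. Call the result $Q_1$. Let $C$ be the presentation complex of $D$, and let $C^1$ be its $1$-skeleton, a finite rose. Let $f\colon C^1\to Q_1$ be a cellular map representing the elements $a_s,b_s\in\pi_1(K_s)$. Let $g\colon C\to K$ be a cellular map inducing $D\leq\pi_1(K)$. Put
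\[
Q_0=Q_1\cup_f(C^1\times[0,1])\cup_gK.
\]
This is a finite $2$-complex. In $\pi_1(Q_1)$ we have $c_e=v_e$ for all $e$, and so
\begin{equation}\label{E.Conj}
f_*(w_i)=z_p^{-1}r_iz_p,
\end{equation}
where $p$ is the initial vertex of the $i$-th cycle.

\medskip\noindent\emph{Asphericity.}
Let $Y'$, $B$ and $\Gamma$ be as in the statement, and put $V=\Gamma*F(a,b)$. Since $s$ has infinite order in $\Gamma$, the map $F(s,a,b)\to V$ is injective. By Theorem~\ref{T.Whitehead}, $B\cup_{R_\cA}Q_1$ is aspherical. Its fundamental group $G_1$ is obtained by amalgamating $V$ with $\pi_1(K_s)$ over $F(s,a,b)$, for each $s$ in turn.

\begin{claim}\label{C.Inj}
The map $f$ induces an embedding $D\to G_1$.
\end{claim}

\begin{proof}
The assignment $t_e\mapsto v_e$ sends $\partial_i$ to $z_p^{-1}r_iz_p=1$ in $V$. So it defines a homomorphism $A\to V$. This is injective, since the $v_e$ along a spanning forest of $\Xi$ are freely independent.

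By the normal form theorem, an amalgam embeds into any amalgam of larger factors over the same subgroup. Hence $D$ embeds into the group obtained by amalgamating $V$ with each $F(a_s,b_s)$ over $A_s$. That group is also the result of amalgamating $V$ with each $L_s$ over $F(s,a,b)$. By the same fact, it embeds into $G_1$.
\end{proof}

Put $B_1=Y'\cup_{R_\cA}Q_1$. By \eqref{E.Conj}, the $i$-th $2$-cell of $B_1\cup_fC$ is attached along a loop freely homotopic to $r_i$. So $B_1\cup_fC$ is homotopy equivalent to $B\cup_{R_\cA}Q_1$, relative to $B_1$. By Claim~\ref{C.Inj} and Theorem~\ref{T.Whitehead}, the double mapping cylinder of
\[
B_1\cup_fC\longleftarrow C\overset{g}{\longrightarrow}K
\]
is aspherical. Its fundamental group is $G_1*_D\pi_1(K)$, which contains $\Gamma$. Finally, $C\times[0,1]$ deformation retracts onto $(C^1\times[0,1])\cup(C\times\{1\})$. Therefore this double mapping cylinder deformation retracts onto $Y'\cup_{R_\cA}Q_0$.
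\end{proof}

\section{Vanishing of K-theory}\label{S.Main}

We can now prove \eqref{R.Main}. The last step is to feed the construction its own output and pass to an ascending HNN extension. This way of obtaining finite presentations is familiar from, for example, \cite{Gri}.

\begin{lemma}\label{L.Block}
Let $B_\Lambda$ be a finite aspherical $2$-complex, and let $\mathbb T$ be the torus with its usual cell structure. There is a finite connected $2$-complex $Q$ containing two disjoint copies $R$ and $R'$ of the three-petalled rose, and a subcomplex $B_\Lambda\vee\mathbb T$ disjoint from $R'$, such that the following hold for every marked complex $Y$.
\begin{enumerate}[(i)]
\item The complex $Y\cup_RQ$, together with $R'$, is a marked complex.
\item The groups $\pi_1(Y)$ and $\pi_1(B_\Lambda\vee\mathbb T)$ embed into $\pi_1(Y\cup_RQ)$.
\item The group $\pi_1(Y\cup_RQ)$ contains a $\pi_1(Y)$-invariant ghost ray.
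\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q_0\supset R_\cA=R\vee R_S$ be given by Theorem~\ref{T.Higman} for the words of Corollary~\ref{C.Words}. Put $Q_2=Q_0\vee B_\Lambda\vee\mathbb T$. Apply these two results with $Y'=Y\vee R_S$. They show that $Y\cup_RQ_2$ is aspherical, and that its fundamental group $\Pi$ has the properties in (ii) and (iii).

Fix generators $h_1,\dots,h_n$ of $\pi_1(Q_2)$. Since $R$ generates $\pi_1(Y)$, their images generate $\Pi$. We return to three generators as in \cite{HNN}. Add three loops $u,v,t$ at the base point of $Q_2$, and attach $2$-cells for the relations
\[
t^{-1}(u^{-i}vu^i)t=h_i\,(u^{-i}vu^i),\qquad1\leq i\leq n.
\]
The elements $u^{-i}vu^i$ are freely independent in $\Pi*F(u,v)$. So are the elements $h_iu^{-i}vu^i$, as one sees by killing $\Pi$. By Theorem~\ref{T.Whitehead}, the union of the new complex with $Y$ is aspherical, and its fundamental group is an HNN extension of $\Pi*F(u,v)$. The elements $u,v,t$ are nontrivial in it, and the relations show that they generate it. To obtain $Q$, attach a cylinder along the rose on $u,v,t$, and let $R'$ be its free end.
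\end{proof}

\begin{theorem}\label{T.Main}
Let $\Lambda$ be a group with a finite aspherical presentation. There is a group $G$ containing $\Lambda$ such that
\begin{enumerate}[(i)]
\item $G$ is the fundamental group of a finite aspherical $2$-complex,
\item $K_0(\cst(G))=K_1(\cst(G))=0$,
\item $KX_0(G)$ has a direct summand isomorphic to $\Z^\N$, and
\item the inclusion $\cstu(\Lambda)\to\cstu(G)$ induces the zero map on K-theory.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Lemma~\ref{L.Block} to the presentation complex $B_\Lambda$ of $\Lambda$. Let $BG$ be the finite $2$-complex obtained from $Q$ by identifying $R'$ with $R$, and let $G=\pi_1(BG)$. This complex has an infinite cyclic cover made of copies $Q^{(j)}$ of $Q$, for $j\in\Z$, where the rose $R'$ of $Q^{(j)}$ is the rose $R$ of $Q^{(j+1)}$. Put
\[
Y_{i,j}=Q^{(i)}\cup\dots\cup Q^{(j)},\qquad Y_j=\bigcup_{i\leq j}Y_{i,j},\qquad H_j=\pi_1(Y_j),
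\]
and equip $Y_{i,j}$ and $Y_j$ with the rose $R'$ of $Q^{(j)}$.

The rose $R$ is itself a marked complex. So Lemma~\ref{L.Block}(i) and induction on $j$ show that every $Y_{i,j}$ is a marked complex. Loops, spheres and homotopies in $Y_j$ lie in some $Y_{i,j}$, and hence $Y_j$ is a marked complex as well. Now $Y_{j+1}=Y_j\cup_RQ$. By Lemma~\ref{L.Block}, $H_j$ embeds into $H_{j+1}$, and $H_{j+1}$ contains an $H_j$-invariant ghost ray.

\medskip
(i) The infinite cyclic cover is the increasing union of the aspherical complexes $Y_j$. So it is aspherical, and so is $BG$. Its fundamental group is $H_\infty=\bigcup_jH_j$, and $G=H_\infty\rtimes\Z$. By Lemma~\ref{L.Block}(ii), $H_0$ contains $\Lambda*\Z^2$.

\medskip
(ii) The algebra $\cst(G,H_\infty)$ is the closure of the increasing union of the algebras $\cst(G,H_j)$. By Theorem~\ref{T.Swindle}, each inclusion $\cst(G,H_j)\to\cst(G,H_{j+1})$ is zero on K-theory. By continuity of K-theory, $K_*(\cst(G,H_\infty))=0$. Moreover,
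\[
\cst(G)\cong\ell_\infty(G,\cK)\rtimes_rG\cong\big(\ell_\infty(G,\cK)\rtimes_rH_\infty\big)\rtimes\Z\cong\cst(G,H_\infty)\rtimes\Z.
\]
The Pimsner--Voiculescu exact sequence \cite{PV} gives $K_*(\cst(G))=0$.

\medskip
(iii) The torus $\mathbb T$ is a subcomplex of $BG$, and its fundamental group embeds into $G$ with infinite index. So its preimage in the universal cover $EG$ is a closed subcomplex which is a disjoint union of infinitely many planes $\Pi_m$. Choose an open $2$-cell $U_m$ in each $\Pi_m$. Since $EG$ is $2$-dimensional, $U_m$ is open in $EG$. The composition
\[
\Z^\N\cong K_0^\lf\Big(\bigsqcup_m\Pi_m\Big)\longrightarrow K_0^\lf(EG)\longrightarrow K_0^\lf\Big(\bigsqcup_mU_m\Big)\cong\Z^\N
\]
restricts each plane to an open disc, and so it is an isomorphism. As $KX_0(G)\cong K_0^\lf(EG)$, this proves (iii).

\medskip
(iv) The inclusion factors through $\cstu(H_0)\to\cstu(H_1)$, which is zero on K-theory by Theorem~\ref{T.Swindle}.
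\end{proof}

\begin{remark}
The classes exhibited in (iii) are the fundamental classes of flat planes in $EG$. The argument for (iv) applies to the group $\Z^2$ which acts on such a plane. So the index of the Dirac operator of the plane vanishes already in the uniform Roe algebra of $G$. We do not know whether all of $K_*(\cstu(G))$ vanishes. The swindle which treats all cosets at once uses the infinite multiplicity available in $\cst(G)$.
\end{remark}

\begin{remark}
Our results concern reduced completions, and they say nothing against the Novikov conjecture on higher signatures. We do not know whether the maximal coarse assembly map can fail to be injective for a finitely generated group. Nor do we know whether the coarse Novikov conjecture can fail for the universal cover of a closed aspherical manifold.
\end{remark}

\end{document}
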